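\documentclass[twoside,a4paper,10pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{enumerate}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}\mathrm{P}}
\def\CH{\mathbb{C}\mathrm{H}}
\def\E{\mathcal{E}}
\def\findemo{\hfill$\square$\\}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{ethm}{Theorem}[section]
\newtheorem{prop}[ethm]{Proposition}
\newtheorem{elem}[ethm]{Lemma}
\newtheorem{erem}[ethm]{Note}

\title{An Obata-type approach to Alexandrov's theorem\\ in complex space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}\begin{tabular}{p{115mm}}
\small{\bf Abstract.} We prove that a closed embedded hypersurface of constant mean curvature in $\CP^n$ is a geodesic sphere if it lies in a ball of radius $\pi/9$. When the mean curvature is large, any radius below $\pi/4$ will do, and $\pi/4$ is optimal. In $\CH^n$ the same conclusion holds whenever $H\geq2n+3\sqrt{n-1}$. No Hopf, convexity or stability assumption is made.
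\end{tabular}\end{center}

\section{Introduction and main results}\label{s:intro}

By a classical theorem of A.\,D.~Alexandrov \cite{Alexandrov}, a closed connected embedded hypersurface of constant mean curvature in Euclidean space, in real hyperbolic space or in an open hemisphere is a geodesic sphere.
His proof uses reflections in hyperplanes.
The later proofs of R.~Reilly \cite{Reilly} and of S.~Montiel and A.~Ros \cite{MontielRos}, and their extension to warped products by S.~Brendle \cite{Brendle}, use conformal gradient fields and end by showing that the hypersurface is umbilic.

These tools are missing in $\CP^n$ and $\CH^n$ for $n\geq2$, although geodesic spheres still have constant mean curvature there.
A version of Alexandrov's theorem for $\CH^2$ was announced by S.~Fornari, K.~Frensel and J.~Ripoll \cite{FFR}, but it was followed by an erratum, and X.~Wang \cite{Wang} records the question as open.
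In $\CP^n$ some smallness assumption is needed, as in the sphere, because of the tubes around linear subspaces.
The known partial answers concern \emph{Hopf} hypersurfaces, for which $J$ maps the normal to a principal direction.
V.~Miquel \cite{Miquel} treated Hopf hypersurfaces of constant mean curvature lying in a ball, A.~Borisenko \cite{Borisenko} obtained global results on compact Hopf hypersurfaces, and Wang \cite{Wang} derived Alexandrov-type theorems for them from a K\"ahler integral formula.
For minimizers of area at fixed volume in $\CH^n$, see the recent preprint of D.~Kalaj \cite{Kalaj}.
We know of no published result without the Hopf condition that covers all embedded hypersurfaces in a given ball of $\CP^n$, however small.\\

Our starting point is the Obata-type theorem of N.~Ginoux, G.~Habib, M.~Pilca and U.~Semmelmann \cite{GHPS}.
They consider a function whose Hessian is $J$-invariant, has two eigenvalues and has the gradient as an eigenvector, and they recover its level sets by following geodesics from its critical set.
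In a complex space form this condition can take the place of umbilicity.
We show that a constant mean curvature hypersurface produces such a function on the domain it bounds.

Throughout, $n\geq2$, and $\CP^n$ and $\CH^n$ have holomorphic sectional curvature $4$ and $-4$.
The mean curvature $H$ is the sum of the principal curvatures, with the sign that makes it positive on small spheres.

\begin{ethm}\label{t:cp}
Let $\Sigma\subset\CP^n$ be a closed connected embedded hypersurface of constant mean curvature $H$, contained in a closed ball of radius $r<\frac{\pi}{4}$.
Then $\Sigma$ is a geodesic sphere in each of the following cases:
\begin{enumerate}[i)]
\item $r\leq\frac{\pi}{9}$;
\item $H\geq\dfrac{4n-2}{\frac{\pi}{4}-r}$.
\end{enumerate}
By contrast, every ball of radius $r>\frac{\pi}{4}$ contains closed connected embedded hypersurfaces of arbitrarily large constant mean curvature that are not spheres.
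\end{ethm}

So Alexandrov's theorem holds in $\CP^n$ on balls whose radius does not depend on $n$, and for large mean curvature the exact analogue of the hemisphere is the ball of radius $\frac{\pi}{4}$.
The same proof applies in $\CH^n$, where comparison with an enclosing sphere shows that $H>2n$ in any case.

\begin{ethm}\label{t:ch}
A closed connected embedded hypersurface of $\CH^n$ with constant mean curvature $H\geq2n+3\sqrt{n-1}$ is a geodesic sphere.
\end{ethm}

We point out that these theorems do not cover all values of $H$. The remaining ranges are listed at the end of the article.

The proof attaches to each $1$-jet of a function an osculating geodesic ball.
We solve a Dirichlet problem whose ellipticity degenerates at $\Sigma$, and show that the centre of the osculating ball then satisfies a divergence identity with no boundary term in the limit.
One term of this identity has no sign.
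We remove it by an integration by parts of a kind familiar from the work of D.~Jerison and J.~Lee \cite{JerisonLee} on the CR sphere and of O.~Munteanu \cite{Munteanu} on the bottom of the spectrum.\\

Section \ref{s:prelim} introduces the Obata-type equation and the osculating balls.
Section \ref{s:proof} contains the divergence identities, the Dirichlet problem and the proofs of both theorems.

\section{Preliminaries}\label{s:prelim}

\subsection{Geodesic balls and an Obata-type equation}\label{ss:obata}

Put $\sigma=1$, $\mathrm c=\cosh$, $\tau=\tanh$ for $\CH^n$, and $\sigma=-1$, $\mathrm c=\cos$, $\tau=\tan$ for $\CP^n$.
We write $X\cdot Z$ for the metric and let complex numbers act on tangent vectors through $J$.
The Hermitian product $\langle X,Z\rangle:=X\cdot Z+i\,X\cdot JZ$ is complex linear in $X$.
All traces are real.

Let $d$ be the distance to a point $o$, with $d<\frac{\pi}{2}$ if $\sigma=-1$.
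The Hessian of $d$ has the eigenvalue $\tau(d)^{-1}+\sigma\tau(d)$ on $J\nabla d$ and the eigenvalue $\tau(d)^{-1}$ on $\{\nabla d,J\nabla d\}^\perp$.
Hence the sphere of radius $\rho$ has mean curvature $m(\tau(\rho))$, where
\[m(\Lambda):=\frac{2n-1}{\Lambda}+\sigma\Lambda,\]
and this is a decreasing function of $\rho$.
Moreover $V:=\mathrm c(d)^2$ and $\beta:=\tau(d)\nabla d$ are smooth and satisfy
\begin{equation}\label{eq:beta}
\nabla V=2\sigma V\beta,\qquad\nabla_X\beta=X-\sigma\langle\beta,X\rangle\beta.
\end{equation}

To a positive function $u$ with $t:=1-\sigma u>0$ we associate
\[\alpha:=-\frac{\nabla u}{2t},\quad q:=|\alpha|^2,\quad\varepsilon:=1-\sigma q,\quad\Lambda:=\sqrt{u+tq},\quad R:=t\varepsilon=1-\sigma\Lambda^2.\]
We call $u$ \emph{admissible} if $R>0$. In that case $\Lambda^2=q+u\varepsilon>q$.
Since $\alpha$ is a gradient, the endomorphism
\[BX:=\nabla_X\alpha-X+\sigma\langle\alpha,X\rangle\alpha\]
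is symmetric. Direct differentiation gives
\begin{equation}\label{eq:basic}
\begin{gathered}
\nabla t=2\sigma t\alpha,\quad\nabla q=2B\alpha+2\varepsilon\alpha,\quad\nabla R=-2\sigma tB\alpha,\quad\nabla\Lambda=\frac t\Lambda B\alpha,\\
\nabla_X(t\alpha)=tX+\sigma\langle X,\alpha\rangle t\alpha+tBX.
\end{gathered}
\end{equation}
By the last formula, if $B=0$ then the Hessian of $u$ is $J$-invariant, has at most two eigenvalues and has $\nabla u$ as an eigenvector. So $B=0$ is an instance of the condition studied in \cite{GHPS}.

On a ball of radius $\rho$ we have the \emph{model function} $u=\sigma\bigl(1-\mathrm c(d)^2/\mathrm c(\rho)^2\bigr)$, where $d$ is the distance to the centre.
It satisfies $\alpha=\tau(d)\nabla d$, $\Lambda=\tau(\rho)$ and $B=0$.
Every admissible $1$-jet is the $1$-jet of a model function, whose ball we call the \emph{osculating ball}.
This has the following consequence, which we use twice:
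\begin{enumerate}
\item[$(*)$] \emph{If an expression is affine in $B$, with coefficients depending only on the $1$-jet of $u$, and vanishes for all model functions, then it equals its part linear in $B$.}
\end{enumerate}

The next statement is the version for domains of the case of an isolated critical point in \cite[Theorem 1.2]{GHPS}.

\begin{prop}\label{p:obata}
Let $\Omega$ be a bounded domain with smooth connected boundary $\Sigma$.
Let $u\in C^0(\overline\Omega)$ be smooth and admissible in $\Omega$, with $B=0$ in $\Omega$ and $u=0$ on $\Sigma$.
Then $\Sigma$ is a geodesic sphere.
\end{prop}

{\it Proof:}
Let $p$ be a maximum point of $u$ and define $\rho$ by $\tau(\rho)^2=u(p)$.
Along a unit speed geodesic $x(d)$ starting at $p$, the equation $B=0$ is an ODE for $\alpha$ with initial value $0$.
Its solution is $\alpha=\tau(d)\dot x$.
Hence $u$ equals the model function of the ball $B(p,\rho)$ for as long as the geodesic stays in $\Omega$.
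The geodesic therefore first meets $\Sigma$ at $d=\rho$.
Thus $\partial B(p,\rho)\subset\Sigma$, and equality holds because $\Sigma$ is connected.
\findemo

We also need the Codazzi equation
\begin{equation}\label{eq:codazzi}
(\nabla_XB)Z-(\nabla_ZB)X=\sigma\bigl(\langle BX,Z\rangle\alpha+\langle\alpha,Z\rangle BX-\langle BZ,X\rangle\alpha-\langle\alpha,X\rangle BZ\bigr).
\end{equation}
To obtain it, write $\nabla\alpha=B+F$, so that $(\nabla_XF)Z=-\sigma\langle\nabla_X\alpha,Z\rangle\alpha-\sigma\langle\alpha,Z\rangle\nabla_X\alpha$.
By the Ricci identity, the left-hand side of (\ref{eq:codazzi}) is a curvature term plus $(\nabla_ZF)X-(\nabla_XF)Z$. Now apply $(*)$.

\subsection{The centre of the osculating ball}\label{ss:centre}

Fix a point $o$, with $V$ and $\beta$ as in (\ref{eq:beta}), and assume that $|\alpha||\beta|<1$. Set
\[\gamma:=1-\sigma\langle\alpha,\beta\rangle,\qquad K:=tV|\gamma|^2,\qquad b:=\frac{\sqrt\varepsilon}{\overline\gamma}\,\beta,\qquad w:=\sqrt\varepsilon\,b-\alpha,\qquad Y:=tKw.\]
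Geometrically, $K/R$ is the value of $V$ at the centre of the osculating ball, and its gradient is a multiple of $BY$.
We shall only use the following formula.

\begin{elem}\label{l:Y}
Let $PZ:=Z+\sigma\langle Z,b\rangle b$ and $NZ:=\frac{2\sigma}{\sqrt\varepsilon}\bigl((Z\cdot\alpha)b-(Z\cdot b)\alpha\bigr)$. Then
\begin{equation}\label{eq:Y}
\nabla_XY=\sigma\langle Y,\alpha\rangle X+\sigma\langle X,\alpha\rangle Y-tK(P+N)BX.
\end{equation}
Here $P$ is symmetric and commutes with $J$, while $N$ is skew-symmetric.
\end{elem}

{\it Proof:}
Put $a:=tV\gamma$ and $\zeta:=a\beta=Kb/\sqrt\varepsilon$, so that $Y=R\zeta-Kt\alpha$.
From (\ref{eq:beta}) and the definition of $B$,
\[\nabla_X\gamma=-\sigma\langle BX,\beta\rangle-\sigma\gamma\bigl(\langle X,\beta\rangle+\langle\alpha,X\rangle\bigr).\]
It follows that $\nabla_Xa=-\sigma tV\langle BX,\beta\rangle+\sigma a(\langle\beta,X\rangle+\langle X,\alpha\rangle)$, and then that
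\[\nabla_X\zeta=aX+\sigma\langle X,\alpha\rangle\zeta-\sigma tV\langle BX,\beta\rangle\beta,\qquad\nabla K=-2\sigma B\zeta.\]
We also have $\sigma\langle\zeta,\alpha\rangle=a-K$ and $\sigma\langle t\alpha,\alpha\rangle=t-R$, whence $Ra-Kt=\sigma\langle Y,\alpha\rangle$.
Differentiating $R\zeta-Kt\alpha$ with (\ref{eq:basic}) gives (\ref{eq:Y}). The derivatives of $R$ and $K$ account for the term with $N$.
\findemo

\section{Proof of the main results}\label{s:proof}

\subsection{An elliptic equation and its divergence identities}\label{ss:identities}

For admissible $u$, put
\[\theta:=\frac{tq}{\Lambda^2}=1-\frac u{\Lambda^2},\qquad GX:=X-\frac t{\Lambda^2}(X\cdot\alpha)\alpha,\qquad\E(u):=\frac t\Lambda\tr(GB)+m(\Lambda).\]
The endomorphism $G$ is the identity on $\alpha^\perp$ and has the eigenvalue $u/\Lambda^2$ on $\alpha$.
For a model function, $\E(u)$ is the mean curvature of the boundary sphere.
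By (\ref{eq:basic}),
\begin{equation}\label{eq:Eexplicit}
\Lambda\,\E(u)=-\frac12\tr(G\nabla^2u)-\frac u{\Lambda^2}+\sigma\bigl((2n-\theta)u-(2-\theta)tq+\Lambda^2\bigr),
\end{equation}
and the last term is at most $(2n+1)\Lambda^2$ in absolute value.
So $\E$ is a quasilinear elliptic operator that degenerates as $u\to0$.

\begin{elem}\label{l:div}
Assume that $\E(u)$ is constant. Let $Z$ be a vector field with
\[\nabla_XZ=(k+\sigma\langle Z,\alpha\rangle)X+\sigma\langle X,\alpha\rangle Z+LBX\]
for some real function $k$ and some endomorphism field $L$. Then
\[\dv\Bigl(\frac{GBZ}{t^n\Lambda}\Bigr)=\frac1{t^n\Lambda}\Bigl(2\sigma\,BJ\alpha\cdot JZ+k\tr(GB)+\tr(GBLB)\Bigr).\]
\end{elem}

{\it Proof:}
Let $S:=\frac t\Lambda GB$ and $S_0X:=\frac t\Lambda(X+\sigma\langle X,\alpha\rangle\alpha)$.
By (\ref{eq:basic}), $\nabla(t\alpha/\Lambda)=S+S_0$.
Write $(\dv S)(Z):=\tr(X\mapsto(\nabla_XS)Z)$.
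The contracted Ricci identity reads
\[(\dv S)(Z)-\nabla_Z\tr S=\nabla_Z\tr S_0-(\dv S_0)(Z)+\mathrm{Ric}(t\alpha/\Lambda,Z).\]
The right-hand side is affine in $B$, and both sides vanish for model functions. So $(*)$ applies.
Put $\lambda:=\langle Z,\alpha\rangle$.
Since $\tr S_0=\frac t\Lambda(2n+2\sigma q)$, the parts linear in $B$ of $\nabla_Z\tr S_0$ and of $(\dv S_0)(Z)$ are, respectively,
\[\Bigl(4\sigma-\frac t{\Lambda^2}(2n+2\sigma q)\Bigr)\nabla_Z\Lambda\]
and
\[-\frac t{\Lambda^2}\bigl(\nabla_Z\Lambda+\sigma\nabla_{\lambda\alpha}\Lambda\bigr)+\sigma\nabla_Z\Lambda+\frac{\sigma t}\Lambda\bigl((Z\cdot\alpha)\tr B-BJ\alpha\cdot JZ\bigr).\]
The equation gives $\nabla_Z\tr S=\bigl(\frac{2n-1}{\Lambda^2}-\sigma\bigr)\nabla_Z\Lambda$.
Using $1-t=\sigma u$, the coefficients of $\nabla_Z\Lambda$ add up to $\sigma(2n+1)u/\Lambda^2$. Furthermore,
\begin{gather*}
\alpha\cdot SZ=\frac u{\Lambda^2}\nabla_Z\Lambda,\qquad J\alpha\cdot SJZ=\frac t\Lambda BJ\alpha\cdot JZ,\\
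\tr(S\circ\lambda)=\frac t\Lambda(Z\cdot\alpha)\tr B-\frac t{\Lambda^2}\nabla_{\lambda\alpha}\Lambda.
\end{gather*}
Therefore
\[(\dv S)(Z)=\sigma\bigl((2n+1)\,\alpha\cdot SZ+J\alpha\cdot SJZ-\tr(S\circ\lambda)\bigr).\]
On the other hand, the assumption on $Z$ gives
\[\tr(S\nabla Z)=k\tr S+\sigma\tr(S\circ\lambda)+\sigma(\alpha\cdot SZ+J\alpha\cdot SJZ)+\tr(SLB).\]
The sum of the last two lines is $\dv(SZ)$.
Multiplying $SZ$ by $t^{-n-1}$ removes the term $\sigma(2n+2)\,\alpha\cdot SZ$, and the claim follows.
\findemo

The field $Z=t\alpha$ satisfies the assumption with $k=R$ and $L=t\,\mathrm{Id}$. Hence
\begin{equation}\label{eq:Lambda}
\dv\bigl(t^{-n}G\nabla\Lambda\bigr)=\frac1{t^n\Lambda}\Bigl(2\sigma t\,BJ\alpha\cdot J\alpha+R\tr(GB)+t\tr(GB^2)\Bigr).
\end{equation}
The field $Z=Y$ satisfies it with $k=0$ and $L=-tK(P+N)$.
As $BNB$ is skew-symmetric, we obtain with $j:=BJY$
\begin{equation}\label{eq:divY}
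\dv\Bigl(\frac{GBY}{t^n\Lambda}\Bigr)=\frac1{t^n\Lambda}\Bigl(2\sigma\,j\cdot J\alpha-tK\tr(GBPB)\Bigr).
\end{equation}
The term $j\cdot J\alpha$ is linear in $B$ and has no sign. We cancel it with the smooth vector field
\[I:=qJj+(j\cdot J\alpha)\alpha-(j\cdot\alpha)J\alpha.\]
Where $\alpha\neq0$, let $X^h$ be the projection of $X$ onto $\{\alpha,J\alpha\}^\perp$.
Let $e_1,\dots,e_{2n-2}$ be an orthonormal basis of that space and put $\tr^hB:=\sum Be_i\cdot e_i$.
Then $I=qJj^h$, so $I$ is tangent to the level sets of $u$.

\begin{prop}\label{p:main}
Assume that $\E(u)$ is constant and that $P$ is positive definite. Let
\[\Xi:=\frac1{t^n\Lambda}\Bigl(GBY-\frac\sigma{n-1}I\Bigr).\]
Then $\dv\Xi=-t^{1-n}\Lambda^{-1}KQ$, where $Q=\tr(BPB)$ at points with $\alpha=0$.
At other points put $\nu:=\alpha/|\alpha|$, $q':=q/(n-1)$ and
\[\ell^2:=|BJ\nu|^2+\sum|Be_i|^2,\qquad\mu^2:=|\langle BJ\nu,b\rangle|^2+\sum|\langle Be_i,b\rangle|^2.\]
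There we have
\begin{equation}\label{eq:Q}
Q\geq(1-q')(\ell^2+\sigma\mu^2)-\frac{2q'|\alpha|}{\sqrt\varepsilon}\,\ell\mu-\sqrt{\frac2{n-1}}\,|\alpha||w|\,\ell^2+\frac u{\Lambda^2}PB\nu\cdot B\nu.
\end{equation}
\end{prop}

{\it Proof:}
The field $I$ vanishes to second order where $\alpha=0$, so there the claim is (\ref{eq:divY}). Assume $\alpha\neq0$.

We have $\dv\alpha=2n+\tr B$, $\dv(J\alpha)=0$ and $[\alpha,J\alpha]=JB\alpha-BJ\alpha-2\sigma qJ\alpha$.
Hence the terms of $\dv I$ in which $j$ is not differentiated add up to
\[j\cdot\bigl((2n-2+\tr B)J\alpha-JB\alpha-BJ\alpha\bigr)=(2n-2+\tr^hB)\,j\cdot J\alpha-j\cdot(JB\alpha+BJ\alpha)^h.\]
The other terms add up to $-q\sum\nabla_{e_i}j\cdot Je_i$, and
\[\nabla_{e_i}j\cdot Je_i=(\nabla_{e_i}B)Je_i\cdot JY+J\nabla_{e_i}Y\cdot BJe_i.\]
Since $(Je_i)$ is another orthonormal basis, (\ref{eq:codazzi}) gives $\sum(\nabla_{e_i}B)Je_i=-\sigma(\tr^hB)J\alpha$.
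By (\ref{eq:Y}),
\[\sum J\nabla_{e_i}Y\cdot BJe_i=\sigma(Y\cdot\alpha)\tr^hB-tK\sum J(P+N)Be_i\cdot BJe_i.\]
The two terms containing $(Y\cdot\alpha)\tr^hB$ cancel.
Finally, $I\cdot\nabla t=0$ and $I\cdot\nabla(\Lambda^{-1})=\Lambda^{-1}\theta\,j\cdot(JB\alpha)^h$.
Combining this with (\ref{eq:divY}) and $j=tKBJw$, we find
\begin{equation}\label{eq:Qexact}
\begin{split}
Q=\tr(GBPB)+\frac\sigma{n-1}\Bigl(&q\sum J(P+N)Be_i\cdot BJe_i+(\tr^hB)\,BJw\cdot J\alpha\\
&-BJw\cdot\bigl((1-\theta)JB\alpha+BJ\alpha\bigr)^h\Bigr).
\end{split}
\end{equation}

We now estimate the terms. First, $\tr(GBPB)=\ell^2+\sigma\mu^2+\frac u{\Lambda^2}PB\nu\cdot B\nu$.
As $P$ is positive and commutes with $J$,
\[\Bigl|\sum JPBe_i\cdot BJe_i\Bigr|\leq\sum PBe_i\cdot Be_i\leq\ell^2+\sigma\mu^2.\]
By the Cauchy--Schwarz inequality, $\bigl|\sum JNBe_i\cdot BJe_i\bigr|\leq2|\alpha|\ell\mu/\sqrt\varepsilon$.
For the last two terms of (\ref{eq:Qexact}), put
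\[x^2:=\sum|(Be_i)^h|^2,\qquad y^2:=|(B\nu)^h|^2+|(BJ\nu)^h|^2,\qquad z:=|BJ\nu|.\]
Then $\sum|Be_i|^2=x^2+y^2$ and $\ell^2=x^2+y^2+z^2$.
The sum of these two terms is at most
\[|\alpha||w|\Bigl(\sqrt{2n-2}\,xz+\sqrt2\,y\sqrt{x^2+y^2}\Bigr)\leq\sqrt{2n-2}\,|\alpha||w|\,\ell^2\]
in absolute value, because $xz\leq\frac12(x^2+z^2)$ and $y\sqrt{x^2+y^2}\leq y^2+\frac12x^2$. This proves (\ref{eq:Q}).
\findemo

\subsection{The Dirichlet problem}\label{ss:dirichlet}

From now on, $\Sigma$ is a closed connected embedded hypersurface of constant mean curvature $H$. If $\sigma=-1$, it lies in a closed ball of radius less than $\frac\pi4$.
It bounds a bounded domain $\Omega$, which lies in that ball if $\sigma=-1$.
We denote the outer unit normal by $\nu$.
Constants $c,C>0$ are independent of the parameter $s$ below.

Suppose that $u$ is admissible on $\overline\Omega$, that $u\geq s$, and that $u=s$ on $\Sigma$.
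Along $\Sigma$ we then have $\alpha=T\nu$ with $T\geq0$, and $\Lambda^2=s+tT^2$.
The trace of $B$ over $T\Sigma$ equals $TH-(2n-1)-\sigma T^2$.
So on $\Sigma$ the equation $\E(u)=h$ becomes
\begin{equation}\label{eq:bdry}
\frac{ts}{\Lambda^3}\,B\nu\cdot\nu=h-H\sqrt{t\Bigl(1-\frac s{\Lambda^2}\Bigr)}-\frac{2n\sigma s}\Lambda.
\end{equation}

\begin{prop}\label{p:exist}
Let $0<\Lambda_1<1$ satisfy
\begin{equation}\label{eq:threshold}
H>m(\Lambda_1)+\frac{\Lambda_1^3}{1-\sigma\Lambda_1^2}=\frac{2n-1}{\Lambda_1}+\frac{\sigma\Lambda_1}{1-\sigma\Lambda_1^2}.
\end{equation}
Fix $f\in C^\infty(\overline\Omega)$ with $f>0$ in $\Omega$, and with $f=0$ and $\partial_\nu f<0$ on $\Sigma$.
Then for all small $s>0$ there are a number $h=H+O(s)$ and an admissible $u\in C^\infty(\overline\Omega)$ such that
\begin{enumerate}[i)]
\item $\E(u)=h$ in $\Omega$ and $u=s$ on $\Sigma$;
\item $\Lambda<\Lambda_1$ on $\overline\Omega$;
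\item $u\geq s+s^{2/5}f$ and $u\geq s+cf^2$.
\end{enumerate}
\end{prop}

{\it Proof:}
Put $h:=H-C_0s$, where $C_0$ is so large that the right-hand side of (\ref{eq:bdry}) is negative for $\Lambda=\Lambda_1$ and all small $s$.
For small $s$ we have $h>0$, and (\ref{eq:threshold}) still holds with $h$ in place of $H$.

\emph{A height bound.}
Let $\tau(\rho_1)=\Lambda_1$ and let $r_0$ be the inradius of $\Omega$.
A largest inscribed ball touches $\Sigma$, so $m(\tau(r_0))\geq H>m(\Lambda_1)$. Hence $r_0<\rho_1$.
The function $U(d):=\sigma(1-\mathrm c(d)^2/\mathrm c(\rho_1)^2)$ decreases from $\Lambda_1^2$ to $0$ on $[0,\rho_1]$, and $U'^2=4(1-\sigma U)(\Lambda_1^2-U)$.
So the inequality $\Lambda\leq\Lambda_1$ implies that $U^{-1}(u)$ has gradient of length at most $1$ wherever $u<\Lambda_1^2$.
If moreover $u=s$ on $\Sigma$, then following shortest segments from $\Sigma$ gives, for small $s$,
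\[u\leq u_*:=U\bigl(\tfrac12(\rho_1-r_0)\bigr)<\Lambda_1^2.\]

\emph{A homotopy.}
Choose a smooth function $\chi(\Lambda)\in[0,1]$ that equals $1$ for $\Lambda^2\leq u_*$ and $0$ near $\Lambda_1$.
The operator
\[\E_0(u):=\frac t\Lambda\bigl(\tr(GB)+2n\bigr)+\frac{u-s}\Lambda\]
has the same principal part as $\E$.
At critical points of $u$ it equals $(-\frac12\Delta u+u-s)/\Lambda$, where $\Delta=\tr\nabla^2$.
For $\lambda\in[0,1]$ consider the problem
\begin{equation}\label{eq:homotopy}
(1-\lambda\chi)(\E(u)-h)+\lambda\chi\,\E_0(u)=0,\qquad u|_\Sigma=s.
\end{equation}
We claim that any solution with $u\geq\frac s2$ and $\Lambda\leq\Lambda_1$ satisfies $u\geq s$ and $\Lambda<\Lambda_1$.

At an interior minimum with $u<s$ we would have $\E_0(u)<0$ and, by (\ref{eq:Eexplicit}), $\E(u)<0<h$. This is impossible, so $u\geq s$.

Suppose that $\Lambda=\Lambda_1$ at some point. Near that point the equation is $\E(u)=h$.
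If the point lies on $\Sigma$, then $T>0$ there, and (\ref{eq:bdry}) gives $\partial_\nu\Lambda=\frac{tT}\Lambda B\nu\cdot\nu<0$. This cannot happen at a maximum of $\Lambda$.
If the point is interior, then $B\alpha=0$ there and the left-hand side of (\ref{eq:Lambda}) is nonpositive.
Since $|B|^2+2\sigma BJ\alpha\cdot J\alpha\geq-q^2$, we get $R\tr(GB)\leq tq^2$. Thus
\[h-m(\Lambda_1)=\frac t{\Lambda_1}\tr(GB)\leq\frac{(tq)^2}{R\Lambda_1}\leq\frac{\Lambda_1^3}{1-\sigma\Lambda_1^2},\]
which contradicts the choice of $h$. This proves the claim.

For fixed $s$, the equations (\ref{eq:homotopy}) are uniformly elliptic on the set where $u\geq\frac s2$ and $\Lambda\leq\Lambda_1$.
Their solutions in this set are bounded in $C^1$, hence in some $C^{1,\kappa}(\overline\Omega)$ by the Ladyzhenskaya--Ural'tseva estimate \cite[Theorem 13.7]{GT}. By Schauder theory they are smooth up to the boundary.
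So the Leray--Schauder degree of (\ref{eq:homotopy}) on $\{u>\frac s2,\ \Lambda<\Lambda_1\}$, intersected with a large $C^{1,\kappa}$-ball, is defined and independent of $\lambda$.

Let $\lambda=1$. At an interior maximum with $u>s$ we would have $\Lambda^2=u\leq u_*$, hence $\chi=1$ and $\E_0(u)>0$.
So $u\equiv s$ is the only solution.
The linearization there is $s^{-1/2}(1-\frac12\Delta)$, which is invertible under Dirichlet conditions.
The degree is therefore $\pm1$, and at $\lambda=0$ we obtain a solution with i) and ii).

\emph{Lower bounds.}
Consider the two families
\[v=s+\eta f\quad(0\leq\eta\leq s^{2/5})\qquad\text{and}\qquad v=s+\eta f^2\quad(0\leq\eta\leq c).\]
For the first, $v/\Lambda^2\geq C^{-1}s^{1/5}$ and $|\nabla^2v|+\Lambda^2\leq Cs^{2/5}$.
For the second, $v/\Lambda^2\geq(1+C\eta)^{-1}$ and $|\nabla^2v|+\Lambda^2\leq C(\eta+s)$.
If $c$ and $s$ are small, (\ref{eq:Eexplicit}) gives $\E(v)<0<h$ in both cases.

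In either family, we have $u\geq v$ for $\eta=0$.
Whenever $u\geq v$, there is no interior contact point, since $h=\E(u)\leq\E(v)$ would hold there.
Also $\partial_\nu(u-v)<0$ on $\Sigma$ by Hopf's lemma.
So the set of $\eta$ with $u\geq v$ is both open and closed in the parameter interval, which proves iii).
\findemo

\begin{prop}\label{p:criterion}
Let $\Lambda_1$ be as in Proposition \ref{p:exist}, and let $o$ be a point with $\Lambda_1|\beta|<1$ on $\overline\Omega$.
Assume that there is $c>0$ such that, for every admissible $u$ on $\Omega$ with $\Lambda\leq\Lambda_1$, we have $P\geq c\,\mathrm{Id}$ and the right-hand side of (\ref{eq:Q}) is at least $c\,\ell^2+\frac u{\Lambda^2}PB\nu\cdot B\nu$.
Then $\Sigma$ is a geodesic sphere.
\end{prop}

{\it Proof:}
Let $u=u_s$ be given by Proposition \ref{p:exist}.
The functions $t$ and $K$ are bounded above and below by positive constants, and $Q\geq c\frac u{\Lambda^2}|B|^2$.
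Since $I$ is tangent to $\Sigma$, Proposition \ref{p:main} and the divergence theorem give
\begin{equation}\label{eq:flux}
\int_\Omega u|B|^2\leq C\,\Bigl|\int_\Sigma\frac s{\Lambda^3}\,BY\cdot\nu\,\Bigr|.
\end{equation}
We show that the right-hand side tends to $0$ with $s$.
On $\Sigma$ we have
\[BY\cdot\nu=(Y\cdot\nu)\,B\nu\cdot\nu+Y^\top\cdot\nabla^\Sigma T,\]
where $Y^\top$ is the tangential part of $Y$.
By iii), $T\geq cs^{2/5}$, so $s/\Lambda^2\leq Cs^{1/5}$.
Since $h=H+O(s)$, equation (\ref{eq:bdry}) shows that the first summand contributes $O(s^{1/5})$.

For the second summand, note that on $\Sigma$ the field $Y=t^2V(\varepsilon\gamma\beta-|\gamma|^2\alpha)$ is a polynomial in $T$, while $t$ is constant.
Thus $Y^\top=t^2\sum_kT^kY_k$ is a finite sum, with smooth tangent fields $Y_k$ that do not depend on $s$.
Integration by parts on $\Sigma$ gives
\[\int_\Sigma\frac{sT^k}{\Lambda^3}\,Y_k\cdot\nabla^\Sigma T=\int_\Sigma F_k(T)\dv_\Sigma Y_k,\qquad F_k(T):=\int_T^1\frac{s\,x^k\,dx}{(s+tx^2)^{3/2}}.\]
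Here $0\leq F_k(T)\leq Cs/T^2\leq Cs^{1/5}$. So the right-hand side of (\ref{eq:flux}) is $O(s^{1/5})$.

As $u_s\geq cf^2$, it follows that $B\to0$ in $L^2_{\rm loc}(\Omega)$.
The functions $u_s$ are uniformly Lipschitz by ii), and the fields $\alpha$ are bounded in $L^\infty\cap H^1_{\rm loc}$.
Along a subsequence, $u_s$ converges uniformly to some $u$, and $\alpha$ converges strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$.
The limit satisfies $\nabla_X\alpha=X-\sigma\langle\alpha,X\rangle\alpha$, so it is smooth.
Moreover $u\geq cf^2$, $\Lambda\leq\Lambda_1$, and $u=0$ on $\Sigma$.
Proposition \ref{p:obata} now applies.
\findemo

\subsection{Proof of Theorem \ref{t:cp}}\label{ss:proofcp}

Let $\sigma=-1$ and let $o$ be the centre of the ball, so that $|\beta|\leq\tan r$.
Then $P\geq(1-|b|^2)\mathrm{Id}$, $\mu\leq|b|\ell$ and $\varepsilon\geq1$.
Recall also that $|\alpha|<\Lambda\leq\Lambda_1$.
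By Proposition \ref{p:criterion}, it suffices to find $\Lambda_1<1$ that satisfies (\ref{eq:threshold}) and for which $1-|b|^2$ and
\[D:=(1-q)(1-|b|^2)-2q|\alpha||b|-\sqrt2\,|\alpha||w|\]
have positive lower bounds. We use
\[|b|\leq\frac{\sqrt\varepsilon\,|\beta|}{1-|\alpha||\beta|},\qquad|w|\leq\sqrt\varepsilon\,|b|+|\alpha|.\]

i) We may take $r=\frac\pi9$, so that $\tan r<0.364$. Put $\Lambda_1:=0.37$.
The smallest closed ball about $o$ containing $\Sigma$ touches it, so $H\geq m(0.364)$.
Condition (\ref{eq:threshold}) follows from
\[(2n-1)\Bigl(\frac1{0.364}-\frac1{0.37}\Bigr)>0.13>0.364-\frac{0.37}{1+0.37^2}.\]
Furthermore $q<0.137$, $\sqrt\varepsilon<1.067$, $|b|<0.45$ and $|w|<0.86$.
Hence $D>0.68-0.05-0.46>0$.

ii) By i) we may assume $r>\frac\pi9$, so that $\delta:=\frac\pi4-r<0.437$. Put $\Lambda_1:=\frac\delta2$.
Then $H\geq(2n-1)/\Lambda_1$, which implies (\ref{eq:threshold}).
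Write $|\alpha|=\tan d$, so that $d\leq\frac\delta2$.
We have $|b|\leq\sin r/\cos(r+d)$, and therefore
\[1-|b|^2\geq\frac{\cos(2r+d)\cos d}{\cos^2(r+d)}\geq\cos(2r+d)\geq\sin\frac{3\delta}2\geq1.39\,\delta.\]
Also $q<0.048$ and $|w|<1.25$.
Hence $D>(1.32-0.05-0.89)\,\delta>0$.\\

It remains to construct the examples. They are an equivariant version of the tubes of R.~Mazzeo and F.~Pacard \cite{MazzeoPacard}.
The closed geodesic $\Gamma:=\{[e^{i\vartheta}:e^{-i\vartheta}:0:\dots:0]\}$ lies at distance $\frac\pi4$ from $[1:0:\dots:0]$.
Let $\mathcal G$ be the group generated by the matrices $\mathrm{diag}(e^{i\vartheta},e^{-i\vartheta},1,\dots,1)$ and the geodesic symmetry at $p:=[1:1:0:\dots:0]$.
It acts transitively on $\Gamma$, and the stabilizer of $p$ contains an element acting as $-\mathrm{Id}$ on the normal space of $\Gamma$.

For small $\eta>0$, consider the hypersurfaces $\{\exp(\eta(1+\phi(v))v)\}$, where $v$ runs over the unit normal bundle of $\Gamma$ and $\phi$ is $\mathcal G$-invariant and small in $C^{2,\kappa}$.
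Such functions $\phi$ correspond to the functions on the unit sphere $\mathbb S^{2n-2}$ normal to $\Gamma$ at $p$ that are invariant under the stabilizer. In particular they are even.
The mean curvature multiplied by $\eta$ extends smoothly to $\eta=0$, where it is the mean curvature of the Euclidean cylinder over the radial graph of $1+\phi$.
Its derivative in $\phi$ at $(\eta,\phi)=(0,0)$ is $-\Delta_{\mathbb S^{2n-2}}-(2n-2)$.
The kernel of this operator consists of the linear functions, so it is invertible on the invariant functions.
The implicit function theorem yields, for all small $\eta$, an embedded hypersurface with $H=(2n-2)/\eta$ within distance $2\eta$ of $\Gamma$.
It is a sphere bundle over a circle, so it is not a sphere.
\findemo

\subsection{Proof of Theorem \ref{t:ch}}\label{ss:proofch}

Let $\sigma=1$ and let $o$ be any point. Then $|\beta|<1$ and $P\geq\mathrm{Id}$.
Put $k:=\sqrt{n-1}\geq1$ and $\Lambda_1:=\frac k{k+1}$.
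The right-hand side of (\ref{eq:threshold}) equals
\[2n+2k-1+\frac1k+\frac{k(k+1)}{2k+1}\leq2n+\frac83k,\]
so (\ref{eq:threshold}) holds.

Where $\alpha\neq0$, write $\beta=\beta_1\nu+\beta^h$ with $\nu=\alpha/|\alpha|$ and $\beta_1\in\C$.
Then $\overline\gamma\,w=(\beta_1-|\alpha|)\nu+\varepsilon\beta^h$, and
\[|\gamma|^2-\bigl|\beta_1-|\alpha|\bigr|^2=\varepsilon(1-|\beta_1|^2)\geq\varepsilon^2|\beta^h|^2.\]
Hence $|w|\leq1$. From $|\alpha|\leq\Lambda_1$ we also get
\[q'\leq\frac14,\qquad\sqrt{\frac2{n-1}}\,|\alpha|\leq\frac1{\sqrt2},\qquad\frac{q'^2q}\varepsilon\leq\frac{k^2}{(k+1)^4(2k+1)}\leq\frac1{48}.\]
So the first three terms on the right of (\ref{eq:Q}) add up to at least
\[0.04\,\ell^2-\frac2{\sqrt{48}}\,\ell\mu+\frac34\mu^2\geq\Bigl(0.04-\frac1{36}\Bigr)\ell^2.\]
Proposition \ref{p:criterion} completes the proof.
\findemo

\begin{erem}
{\rm The constant $\frac\pi9$ is dictated by the case $n=2$.
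The negative terms in (\ref{eq:Q}) carry coefficients that tend to $0$ as $n\to\infty$, and for large $n$ one may take $\Lambda_1$ close to $\tan r$.
Since $\sin r<\cos2r$ for $r<\frac\pi6$, Theorem \ref{t:cp}\,i) holds with any given radius $r<\frac\pi6$ once $n$ is large enough.}
\end{erem}

Two ranges are not decided by these results.
In $\CP^n$ it is natural to expect that Theorem \ref{t:cp} holds for every $r<\frac\pi4$ with no condition on $H$. Our argument stops short of this because the centres of the osculating balls may leave the region where $P$ is positive.
In $\CH^n$ we do not treat $2n<H<2n+3\sqrt{n-1}$. As $H\to2n$, both the gradient bound of Proposition \ref{p:exist} and the estimate (\ref{eq:Q}) break down.

\end{document}
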